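\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\CC{\mathbb C}\def\DD{\mathbb D}
\def\O{\mathcal O}\def\L{\mathcal L}\def\E{\mathcal E}\def\B{\mathcal B}
\def\a{\mathbf a}\def\y{\mathbf y}\def\1{\mathbf 1}
\def\p{\partial}\def\lan{\langle}\def\ran{\rangle}
\def\ev{\operatorname{ev}}\def\td{\operatorname{td}}\def\ch{\operatorname{ch}}
\def\wt{\operatorname{wt}}\def\age{\operatorname{age}}\def\ad{\operatorname{ad}}

\title[Frobenius structures for Fano orbifolds]{Frobenius structures\\ in orbifold quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quantum connection of any Fano orbifold, deformed along all sectors of age less than $1$, has an overconvergent Frobenius structure at all but finitely many primes $p$. Its constant term takes the sector of $g$ to that of $g^p$ and multiplies by a $p$-adic Gamma class, whose scalar part is the Gross--Koblitz expression for Gauss sums. This is the orbifold form of the $p$-adic Gamma conjecture of Bai, Pomerleano and Seidel. We also show that the connection is solved by $E$-functions, and is therefore of exponential type.
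\end{abstract}

\maketitle

\section*{The Frobenius matrix}

Let $X$ be a {\em Fano orbifold} of dimension $n$: a connected smooth Deligne--Mumford stack over $\CC$ with projective coarse space and ample $-K_X$. Fix a common multiple $N$ of the orders of its stabilizers. Let $I$ be the rigidified inertia stack, and $H=H^*(I;\QQ)$. The components of $I$ are called {\em sectors}. On the sector of an element $g$ of order $r$, each Chern root $x$ of $T_X$ comes with an {\em exponent} $a\in[0,1)$, the eigenvalue of $g$ being $e^{2\pi ia}$. The sum of the exponents is $\age g$.

Let $\nu$ act on $H^j$ by $\lfloor j/2\rfloor$, and put $\mu=\nu+\age$. The spectrum of $\mu$ lies in $[0,n]$. For $m$ prime to $N$, let $\sigma_m$ be the automorphism of $H$ induced by $g\mapsto g^m$.

We use Novikov's variables $Q^d$, of degree $c_1(d)$, and a variable $t_g$ of degree $1-\age g$ for each sector of age $<1$. A monomial in all these variables is written $Q^\beta$, and its degree is $|\beta|\in\frac1N\ZZ$. Nonconstant monomials have positive degree, and only finitely many have degree below a given bound. Put $\tau=\sum t_g\1_g$.

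Let $X_{l,d}$ be the stack of genus $0$ twisted stable maps of degree $d$ with markings $0,\infty,1,\dots,l$, as in \cite{AGV}. Denote by $\psi_i$ the cotangent classes of the coarse curve, by $\phi_i$ the class $\ev_i^*\phi$, and by $\check\ev$ the map $\ev_0$ followed by $g\mapsto g^{-1}$. For a collection $\alpha$ of classes on these stacks, put
\[ \lan\alpha\ran=\sum_{(l,d)\ne(0,0)}\frac{Q^d}{l!}\ r\,\check\ev_*\left(\alpha\cap[X_{l,d}]^{vir}\right).\]
The fundamental solution of quantum cohomology at $\tau$ is
\[ S(z,Q)\,\phi=\phi+\left\lan\frac{\tau_1\cdots\tau_l\,\phi_\infty}{z-\psi_0}\right\ran .\]
It satisfies $(z\p_D+D)S=S\,(D\star)$ for $D\in H^2(X)$, where $\p_DQ^d=D(d)Q^d$, and $z\p_{t_g}S=S\,(\1_g\star)$. In particular,
\begin{equation}\label{qde} (z\p+c_1)S=SE_0,\qquad \p Q^\beta:=|\beta|Q^\beta, \end{equation}
where $E_0$ is quantum multiplication by the Euler field.

The product of $Q^\beta$ with a map from the $\mu'$-eigenspace of $\mu$ to the $\mu''$-eigenspace is given the {\em weight} $|\beta|+\mu''-\mu'$. We write $\wt$ for the corresponding grading operator. By the dimension formula, $S$ has integer weights, and $S(z,Q)=z^{-\wt}S(1,Q)$. The matrix $E_0$ has weight $1$, and so is polynomial.

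Let $p\nmid N$ be an odd prime, $\Gamma_p$ Morita's Gamma function, and $\varpi\in\CC_p$ a root of $\varpi^{p-1}=-p$. Define
\[ \Phi_0=\sigma_p\circ\prod_x\frac{\varpi^{-\lfloor pa\rfloor}}{\Gamma_p(\{pa\}-\varpi x)}\circ p^{-\nu},\]
where $\Gamma_p$ is expanded into its Taylor series at $\{pa\}\in\ZZ_p$. Since $D\Phi_0=p\,\Phi_0D$, the matrix
\[ \Phi=S(1/\varpi,Q)^{-1}\,\Phi_0\,S(1/\varpi,Q^p) \]
is a formal isomorphism to the quantum connection at $z=1/\varpi$ from its pull-back by $Q^\beta\mapsto Q^{p\beta}$.

\medskip

{\tt Theorem 1.} {\em For all but finitely many $p$, the matrices $\Phi$ and $\Phi^{-1}$ are overconvergent. That is, for some $R>1$ their coefficients at $Q^\beta$ have $p$-adic norm $O(R^{-|\beta|})$.}

\medskip

We will find the two copies of $S$ in $\Phi$ as the leading terms of one matrix $T(q)$, at $q=1$ and at the primitive $p$th roots of unity. This matrix is defined in K-theory, and so has integral coefficients. The theorem will follow from the maximum principle on a $p$-adic disc containing all these roots.

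\section*{Two-point functions}

Let $\pi$ be the projection of the universal curve, $f$ the universal map, and $\omega=c_1(\omega_{log})$. Call a node {\em separating} if it separates $0$ from $\infty$, and {\em lateral} otherwise. Boundary divisors are pulled back from the stack of coarse curves, and $\iota_*$ denotes their Gysin maps. The normal class is $-\psi'-\psi''$, where one prime refers to the side of the marking $0$. For separating nodes, the splitting axiom \cite{AGV} reads
\begin{equation}\label{split} \left\lan\sum\iota_*(\alpha'\alpha'')\right\ran=\lan\alpha'\,\lan\alpha''\ran_\infty\ran .\end{equation}

Call a class {\em admissible} if it has the form
\[ \Omega=\exp\Big(\pi_*\kappa+\sum_{\rm lateral}\iota_*\theta(\psi',\psi'')\Big)\prod_{i=1}^l\a(\psi_i)_i ,\]
with the following even data:

(i) $\kappa=\sum_jf^*(\kappa_j)\,\omega^j$, where $\kappa_j\in H^*(X)$, has complex degree $\ge2$;

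(ii) $\theta$ is a power series with coefficients in $H$, evaluated at the node;

(iii) $\a\in H[[\psi]][[Q]]$ vanishes at $Q=0$, and $\a-\tau$ consists of terms $Q^\beta\phi\,\psi^k$ whose weight $|\beta|+\mu(\phi)+k$ is an integer $\ge2$.

\noindent Algebraic numbers are allowed as coefficients. On a separating divisor, $\Omega$ restricts to $\Omega'\Omega''$. For $\y\in H[[\psi]][[Q]]$, put
\[ v(\y)=\y(-z)+\left\lan\frac{\Omega\,\y(\psi_\infty)_\infty}{z-\psi_0}\right\ran ,\]
and let $S_\Omega$ be the restriction of $v$ to inputs independent of $\psi$.

\medskip

{\tt Lemma 1.} {\em Let $\Omega$ be admissible.

(a) Every $v(\y)$ lies in $S_\Omega H[[z]][[Q]]$.

(b) $S_\Omega$ has integer weights, and $z^{\wt}S_\Omega$ is regular at $z=0$, with value $S(1,Q)$.

(c) $S'=e^{\kappa_0/z}S_\Omega$ satisfies $(z\p_z+\wt)S'=S'E/z$, where $E$ does not depend on $z$ and has weights $\ge2$.}

\medskip

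{\tt Proof.} On the coarse universal curve,
\begin{equation}\label{rel} \psi_0=[\infty]-[0]+\sum_{\rm separating}[C''], \end{equation}
where $C''$ is the part of the curve beyond the node (cf.\ \cite{LP}). Indeed, the right side has degree $0$ on each component of each fiber, and restricts to $\psi_0$ on the section $0$.

(a) On the section $\infty$, (\ref{rel}) gives $\psi_0+\psi_\infty=\sum\iota_*1$. Hence, by (\ref{split}),
\[ v(\psi\y)+z\,v(\y)=S_\Omega\,\lan\Omega\,\y(\psi_\infty)_\infty\ran .\]
The claim follows by induction on the power of $\psi$, since $\psi_\infty$ is nilpotent on each $X_{l,d}$.

(b) Assign the {\em excess} $j-1$ to the degree $j$ part of $\kappa$, $j+1$ to the degree $j$ part of $\theta$, and $j-1$ to the weight $j$ part of $\a$. By the dimension formula, a term of $S_\Omega$ containing $z^{-k}$ has weight $k$ plus its total excess. The only ingredient of excess $0$ is $\tau$.

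(c) Let $\delta$ be the variation of $(\kappa,\theta,\a)$ which multiplies each part by its excess. Then $(z\p_z+\wt)S_\Omega=\delta S_\Omega$. Each term of $\delta\Omega$ involves one distinguished point of the curve: a moving point, a lateral node, or a marking. Applying (\ref{rel}) at this point, we find
\[ \psi_0\,\delta\Omega=\left((\delta\kappa_0)_\infty-(\delta\kappa_0)_0\right)\Omega+\sum_{\rm separating}\iota_*(\Omega'\,\delta\Omega'').\]
Write $z=(z-\psi_0)+\psi_0$ and use (\ref{split}). We get $(z\delta+\delta\kappa_0)S_\Omega=S_\Omega E$, where $E\phi=\delta\kappa_0\,\phi+\lan\delta\Omega\,\phi_\infty\ran$. This is the required equation. \qed

\section*{Expansions at roots of unity}

We need two forms of the Riemann--Roch theorem.

For a bundle with an automorphism $h$ of finite order, define $\ch_h$ and $\td_h$ on a line with Chern class $x$ and eigenvalue $\lambda$ as follows: $\ch_h=\lambda e^x$, while $\td_h=x/(1-e^{-x})$ if $\lambda=1$, and $\td_h=1/(1-\lambda^{-1}e^{-x})$ otherwise. Let $M$ be a stack of stable maps, and $\varphi$ a map from $M$ to a smooth proper Deligne--Mumford stack $Y$. The virtual Kawasaki formula \cite{Toen, To1, RS} says that
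\begin{equation}\label{kaw} \ch\varphi_*(W\otimes\O^{vir})\,\td Y=\sum\varphi_*\left(\ch_h(W)\td_h(T^{vir})\cap[M^h]^{vir}\right).\end{equation}
The sum is over the components $M^h$ of the inertia stack on which the image of $h$ in $Y$ is trivial.

Next, let $\E=f^*W\otimes\omega_{log}^k$ on a universal twisted curve. For a power series $s$, put $s(W)=\sum s^{(j)}(0)\ch_jW$ and $s^{(-1)}=\int_0s$. Then, against the virtual class \cite{Ts, Ch},
\begin{multline}\label{grr} s(R\pi_*\E)=\pi_*\sum_{x,\ j\ge0}\frac{B_j}{j!}s^{(j-1)}(x)\,\omega^j+\sum_{\rm markings}A_i(\psi_i)\\ +\sum_{\rm nodes}\iota_*\frac{A'(\psi')+A''(\psi'')-s(\E^{inv})}{-\psi'-\psi''}.\end{multline}
Here $x$ runs over the Chern roots of $\E$. At a marking or a branch of a node where they have exponents $a$, we put
\[ A(\psi)=-\sum_{x,\ j\ge1}\frac{B_j(a)}{j!}\,s^{(j-1)}(x)\,\psi^{j-1}.\]

Now we define $T$. There are finitely many pairs $(\beta,g)$ with $\beta\ne0$ and $|\beta|+\age g=1$. For each of them, take $c_{\beta,g}$ {\em colors}. Consider stable maps with markings $0,\infty$ and any number of unordered colored markings. A marking of type $(\beta,g)$ maps to the sector of $g$, and adds $\beta$ to the degree. Let $M_\beta$ be the stack of such maps of total degree $\beta$.

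Let $\tilde I$ be the ordinary inertia stack. The gerbe $M_\beta\times_I\tilde I$ of the marking $0$ carries the orbifold cotangent line $\L$, with $c_1(\L)=\psi_0/r$. Let $K_{\beta,k}$ be the push-forward of $\L^k\otimes\O^{vir}$ to $\tilde I\times I$ by $(\check\ev,\ev_\infty)$. Put
\[ T\phi=\phi+\sum_{\beta\ne0,\ k\ge0}Q^\beta q^{k/r}\,{\rm pr}_{1*}\left(\ch K_{\beta,k}\cdot{\rm pr}_2^*(\phi\td I)\right).\]
By (\ref{kaw}),
\begin{equation}\label{T} T\phi=\phi+\sum_{\beta,\,h}\frac{Q^\beta}{\td I}\ \check\ev_*\left(\frac{\td_h(T^{vir})\,\phi_\infty}{1-q^{1/r}\lambda e^{\psi_0/r}}\cap[M_\beta^h]^{vir}\right),\end{equation}
where $\lambda$ is the eigenvalue of $h$ on $\L$. So the coefficients of $T$ are rational in $w=q^{1/N}$, with poles at roots of unity only. Their weights are integers, by Riemann--Roch on twisted curves. They are polynomial in the numbers $c_{\beta,g}$, which enter (\ref{T}) once for each $h$-orbit of markings. Thus $T$ makes sense for rational $c_{\beta,g}$.

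Let $m$ be prime to $N$. We expand $T$ near a point where $w$ is a primitive $m$th root of unity, writing
\[ q=\zeta e^{-z/m}.\]
Here $\zeta$ and all $\zeta^{1/r}$ are primitive $m$th roots of unity. Put
\[ s_k(x)=-\log(1-\zeta^ke^{-x})\ \text{ if } m\nmid k,\qquad s_k(x)=\log\frac{x}{1-e^{-x}}\ \text{ if } m\mid k.\]
We use principal branches, so that $\sum_{k=1}^ms_k(0)=-\log m$. Let $\tilde s_k=s_k-s_k(0)$. Define
\[ \log\Delta(z)=-\sum_x\ \sum_{0<k/m-a\le1}\ \sum_{j\ge1}\frac{B_j(k/m-a)}{j!}\,s_k^{(j-1)}(x)\,z^{j-1},\]
where $x$ runs over the Chern roots of the virtual bundle $T_X-1$. Finally, put $\tilde Q^\beta=m^{-|\beta|}Q^{m\beta}$.

\medskip

{\tt Proposition} (cf.\ \cite{GiTo, Gi, TT}). {\em There are rational numbers $c_{\beta,g}$ such that for all $m$ and $\zeta$ as above,
\[ T=\sigma_m\,\Delta(z)\,S_\Omega(z,\tilde Q)\,U .\]
Here $U$ is an invertible matrix of power series in $z$ and $Q$, and $\Omega$ is admissible, with $\kappa_0=\sum_x\sum_{k=1}^m\tilde s_k^{(-1)}(x)$.}

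\medskip

{\tt Proof.} {\em 1. Stems.} The terms of (\ref{T}) with $\lambda\ne\zeta^{-1/r}$, together with $\phi$, add up to a power series in $z$. Call it $\y(-z)$.

Take a point $(C,f,h)$ with $\lambda=\zeta^{-1/r}$. Cut $C$ at every node whose stabilizer in $\lan h\ran$ acts nontrivially on its smoothing line. Such nodes persist along $M_\beta^h$. Call the piece containing $0$ the {\em stem}.

Suppose that an automorphism of finite order fixes a point of a component, has trivial image in the stabilizer of $X$ there, and has eigenvalue $1$ on the orbifold cotangent line. Then it is trivial on this component. Indeed, it is trivial on the curve, and an automorphism of a map from a connected curve to $X$ is determined by its value at one point. Moving away from $0$ one component at a time, we see that $h^m$ is trivial on the stem. Since $(m,N)=1$, at any fixed point on the stem $h$ has a unique lift of order dividing $m$ to the orbifold chart, and the image of this lift in the stabilizer of $X$ is trivial.

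If $m>1$, then $h$ rotates a chain of components of the stem, is balanced at the nodes of this chain, and permutes the other components freely. So it has two fixed points besides nodes. One is $0$. The other is the marking $\infty$, or the point where the {\em tail} containing $\infty$ is attached. In either case, and also when $m=1$, we call this point $\infty$. The remaining special points form free orbits, called {\em legs}.

Thus the quotient of the stem is a twisted stable map to $X\times B\ZZ_m$, with prescribed opposite $\ZZ_m$-monodromies at $0$ and $\infty$, and trivial ones at the $l$ legs. The virtual class of such maps pushes forward to $[X_{l,d}]^{vir}/m$ (see \cite{AJT}). The stem has degree $md$. At $0$ and $\infty$, its monodromies in $X$ are the $m$th powers of those of the quotient, and its coarse cotangent classes are $\psi_0/m$ and $\psi_\infty/m$.

After a finite \'etale cover which selects a point in each leg, $M_\beta^h$ becomes a fiber product over $I$. Its factors are the stack of stems, and the inertia stacks of the attached curves with trivial image of the automorphism in $I$. Accordingly, $T^{vir}$ is the sum of the virtual tangent spaces of the pieces, plus the smoothing line and minus $T_I$ at each cut.

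{\em 2. The tail and the legs.} The orbifold cotangent line of the stem at $\infty$ has $\ch_h=\zeta^{1/r}e^{\psi_\infty/mr}$, which is $q^{1/r}$ at $z=-\psi_\infty$. So the sum over all tails, including the empty one, inserts $\sigma_m^{-1}\y(\psi_\infty)$.

For $m=1$, a leg inserts
\[ \a_0(\psi)=\sum c_{\beta,g}Q^\beta\1_g+\sum_{\beta,\ h:\,\lambda\ne1}\frac{Q^\beta}{\td I}\ \check\ev_*\frac{\td_h(T^{vir})}{1-\lambda e^{(\psi+\psi_0)/r}},\]
where the second sum is formed as in (\ref{T}), but without the marking $\infty$. Its coefficients are rational, because Galois conjugation permutes the terms by $h\mapsto h^k$. If $Q^\beta$ occurs in the sector of $g$, then $|\beta|+\age g$ is positive, and is an integer by Riemann--Roch. The coefficient of a weight $1$ term $Q^\beta\1_g$ equals $c_{\beta,g}$ plus a polynomial in the $c_{\beta',g'}$ with $|\beta'|<|\beta|$. We choose the $c_{\beta,g}$ recursively, so that {\em the weight $1$ part of $\a_0$ is $\tau$}.

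For general $m$, a leg carries $m$ cyclically permuted copies of one curve, on which $h^m$ acts. A line with $h^m$-eigenvalue $\lambda$ then contributes $1/(1-\lambda^{-1}e^{-mx})$ to $\td_h$, or $x/(1-e^{-mx})$ if $\lambda=1$. So the integrand of $\a_0$ is multiplied by $m^{j-j_0}$ in degree $j$, where $j_0$ is the relative virtual dimension of $\check\ev$. Hence the leg inserts $\a_0$ with $Q$ replaced by $Q^m$, and with its part of ordinary degree $j$ multiplied by $m^j$.

{\em 3. The class of the stem.} The virtual tangent space of the stem is
\[ R\pi_*(f^*T_X-\omega_{log}^{-1})+\sum_{\rm nodes}(\O(Z)-\O),\]
where $Z$ are the boundary divisors of the stack of twisted curves. The $\zeta^{-k}$-eigenspace of the first summand is an index bundle on the quotient curve. We apply (\ref{grr}) to it with $s=s_k$, and sum over $k$ modulo $m$.

Let $x$ have exponent $a$ on the sector $\check\ev$ of the quotient. In the $k$th eigenbundle, it has exponent $\{k/m-a\}$ at the marking $0$. Since $B_j(1)-B_j(0)=\delta_{j1}$, this marking contributes $\td(I)\,\Delta(\psi_0)$ to $\td_h$. At $\infty$ the exponents are $\{a-k/m\}$, with $a$ now taken on the sector $\ev_\infty$. Since $B_j(1-a)=(-1)^jB_j(a)$, the contribution there is $\Delta(-\psi_\infty)^{-1}$. The separating nodes, together with their terms $\O(Z)$, contribute
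\[ \exp\sum_{\rm separating}\iota_*\frac{\log J}{-\psi'-\psi''},\qquad J(\psi',\psi'')=\frac{\Delta(\psi'')}{\Delta(-\psi')}\,\td\Big(\frac{-\psi'-\psi''}{mr}\Big).\]

What remains comes from the first term of (\ref{grr}), the lateral nodes and the legs. Its degree $0$ part is $m^{-c_1(d)-\sum_i(1-\age g_i)}$, where $g_i$ are the sectors of the legs. This factor turns $Q^{md}$ into $\tilde Q^d$, and $\tau(Q^m)$ into $\tau(\tilde Q)$. Therefore the remaining terms and the leg insertions form an admissible class $\Omega$ in the variables $\tilde Q$. Its $\kappa_0$ is read off from the term $j=0$ of (\ref{grr}).

{\em 4. Summation.} Put $\y_1(\psi)=\Delta(-\psi)^{-1}\sigma_m^{-1}\y(\psi)$ and $J_1=(J-1)/(-\psi'-\psi'')$. The latter is a power series. By the self-intersection formula, the above exponential is the sum over all strata with separating nodes only, with the factor $J_1$ at each node. By (\ref{split}), its effect is to replace $\y_1$ with
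\[ \y_2=\sum_{k\ge0}\mathbf J^k\y_1,\qquad(\mathbf J\y)(\psi):=\lan J_1(\psi,\psi_0)\,\Omega\,\y(\psi_\infty)_\infty\ran .\]
In $\Delta(z)^{-1}\sigma_m^{-1}T\phi$, the factors at the marking $0$ combine with the $1/m$ of Step 1 into
\[ \frac{\Delta(z)^{-1}\Delta(\psi_0)}{m\,(1-e^{(\psi_0-z)/mr})}=\frac{J(-z,\psi_0)}{z-\psi_0}=\frac1{z-\psi_0}+J_1(-z,\psi_0).\]
Since $\y_1+\mathbf J\y_2=\y_2$, we obtain $\Delta^{-1}\sigma_m^{-1}T\phi=v(\y_2)$. Lemma 1(a) provides $U$. It is invertible because it is so modulo $Q$. \qed

\medskip

From now on the numbers $c_{\beta,g}$ are fixed, and $u=1-q$.

We adjust $T$ once more. For $m=1$, write $T=\Delta S_\Omega\Delta^{-1}U_1$. Truncate $U_1^{-1}$ to its terms $Q^\beta u^k$ with $|\beta|\le n$ and $k\le n$, and multiply $T$ on the right by this polynomial. The Proposition remains true. The discarded terms have $\wt+k>0$, so Lemma 1(b) now gives
\begin{equation}\label{lim} u^{\wt}\,T\ \text{ is regular at $q=1$, with value $S(1,Q)$.}\end{equation}

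\section*{Denominators}

Fix a homogeneous basis in $H$, and denote by $\phi_m$ the cyclotomic polynomials.

\medskip

{\tt Lemma 2.} {\em For all but finitely many $p$, each entry of the coefficient at $Q^\beta$ in $T^{\pm1}$ belongs to $\ZZ_{(p)}[w]/\prod_m\phi_m(w)^{n_m}$. For $m$ prime to $N$, one can take $n_m\le|\beta|/m+n$, and $n_m=0$ if $m>N|\beta|$.}

\medskip

{\tt Proof.} All classes $(2n)!\ch K_{\beta,k}$ are integral. So, for $c_{\beta,g}\in\ZZ_{\ge0}$, the Taylor coefficients of the unadjusted $T$ in $w$ and $Q$ lie in one finitely generated subgroup of $\operatorname{End}H$. They are therefore $p$-integral for almost all $p$. Being polynomial in the $c_{\beta,g}$, they remain so for $c_{\beta,g}\in\ZZ_{(p)}$. The adjustment excludes finitely many more primes. As $T\equiv1$ modulo $Q$, the inverse is $p$-integral too.

It remains to bound the poles. By Lemma 1(b), the coefficient at $\tilde Q^{\beta'}$ in $S_\Omega^{\pm1}$ has a pole of order at most $|\beta'|+n$. It contributes to $Q^\beta$ only if $m|\beta'|\le|\beta|$, and $|\beta'|\ge1/N$ for $\beta'\ne0$. \qed

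\medskip

Since $\phi_{p^k}(1)=p$, Lemma 2 and (\ref{lim}) show that for these primes
\begin{equation}\label{den} \lfloor|\beta|\rfloor!\ \operatorname{lcm}(1,\dots,N|\beta|)^n\ \left(S(1,Q)^{\pm1}\right)_\beta\ \text{ is $p$-integral.}\end{equation}

\medskip

{\tt Theorem 2.} {\em Specialize $Q^d$ to a $\overline\QQ^\times$-valued character, and $t_g$ to algebraic numbers. Then the entries of $S$ are $E$-functions of $1/z$. At $z=0$, the connection $z\p_z+\mu-E_0/z$ is formally a direct sum of regular singular connections with rational exponents, twisted by exponentials $e^{\lambda/z}$.}

\medskip

{\tt Proof.} By (\ref{qde}) and homogeneity, $(z\p_z+\mu-c_1/z)S=S(\mu-E_0/z)$. For $S=\sum S_kz^{-k}$, this means that $(k-\ad\mu)S_k=S_{k-1}E_0-c_1S_{k-1}$. Hence $k!\,S_k$ grows at most exponentially at each single place. Outside a finite set of places, (\ref{den}) bounds the common denominator of $j!\,S_j$, $j\le k$, by $\operatorname{lcm}(1,\dots,N(k+n))^{2n}=e^{O(k)}$. So the entries are $E$-functions.

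By Andr\'e's theorem \cite{An}, the differential module generated by an $E$-function of $1/z$ has the stated formal type. This type is preserved by sums, tensor products and subquotients. The matrix $S$ embeds our connection into the tensor product of the module generated by its entries with $z\p_z+\mu-c_1/z$. The latter is regular singular with rational exponents, being conjugate by $z^\nu$ to $z\p_z+\age-c_1$. \qed

\section*{The Gamma class on a $p$-adic disc}

Fix a prime $p\ge5$, $p\nmid N$, for which Lemma 2 holds. Embed $\overline\QQ$ into $\CC_p$, with $|p|=1/p$. Let $\DD$ be the disc $|u|\le p^{-1/p}$. The only roots of unity in it are $1$ and the primitive $p$th roots $\zeta$. We define $w=q^{1/N}$ on $\DD$ by the binomial series. Put
\[ z=-p\log q=u^p+p\ell,\qquad \eta=-\frac{u^p}{p\ell},\qquad b=1-\eta=\frac{z}{p\ell}.\]
Here $\ell=\sum_{k\ne p}u^k/k$, so that $|\ell/u-1|<1$ and $|z|\le|p|$ on $\DD$. Near each $\zeta$, the function $z$ is the coordinate of the Proposition for $m=p$, and $\eta(\zeta)=1$. Also $b(1)=1$, and $|b|=p^{1/p}$ on the boundary of $\DD$.

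Consider
\[ F(y)=\frac1{p\eta}\cdot\frac{1-e^{-z(y+1)}}{z(y+1)}\prod_{k=1}^{p-1}(1-q^ke^{-zy}).\]
We have $1/p\eta=-(\ell/u)\,u^{1-p}$. By Wilson's theorem, $|F(0)-1|<1$ on $\DD$. For $|y|\le p^{1/4}$ we have $|F(y)/F(0)-1|\le p^{-1/2}$. Hence $\log F(y)/F(0)=\sum_{j\ge1}F_jy^j$, with $|F_j|\le p^{-1/2-j/4}$. Put
\[ \gamma(y)=F(0)^y\,\exp\sum_{j\ge1}F_j\,\frac{B_{j+1}(y)-B_{j+1}}{j+1}.\]
The polynomials in the sum take $\ZZ_p$ to $\ZZ_p$, and their coefficients have norm $O(j)$. So $\gamma$ is locally analytic in $y\in\ZZ_p$ and invertible, and its Taylor coefficients are analytic on $\DD$. It satisfies $\gamma(0)=1$ and $\gamma(y+1)=F(y)\gamma(y)$. At $q=1$ we have $F(y)=-\prod_{k<p}(k+py)$, and therefore
\begin{equation}\label{mor} \gamma(y)\big|_{q=1}=-\Gamma_p(1+py).\end{equation}

Define a meromorphic matrix on $\DD$ by
\[ G=\sigma_p\circ\prod_x\Big[\gamma(y)\prod_{k=1}^{\lfloor pa\rfloor}(1-q^ke^{-zy})\Big]_{y=x/z-a}\circ(p\eta)^\nu .\]

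\medskip

{\tt Lemma 3.} {\em Up to a scalar factor in $\CC_p[[z]]^\times$, the expansion of $G$ at each $\zeta$ is
\[ \sigma_p\,\Delta(z)\,e^{-\kappa_0/z}\,\eta^{-c_1/z}\,(p\eta)^\mu .\]}

{\tt Proof.} The summand $-1$ of $T_X-1$ contributes a scalar. Put
\[ \B_k(x)=\sum_{j\ge0}\frac{B_j}{j!}\,\tilde s_k^{(j-1)}(x)\,z^{j-1},\quad\text{so that}\quad \B_k(x+z)-\B_k(x)=\tilde s_k(x).\]
With $y=x/z-a$, the factor of a root $x$ in $\Delta e^{-\kappa_0/z}\eta^{-c_1/z}(p\eta)^{\age}$ is
\[ p^a\eta^{-y}\exp\Big(-\sum_{k=\lfloor pa\rfloor+1}^{\lfloor pa\rfloor+p}\left[\B_k(zy+kz/p)+(k/p-a-1/2)\,s_k(0)\right]\Big).\]
The terms $a\,s_k(0)$ cancel $p^a$. Replacing each index $k>p$ with $k-p$ splits off the product $\prod_{k=1}^{\lfloor pa\rfloor}(1-q^ke^{-zy})$. Up to a constant independent of $a$, we are left with
\[ \eta^{-y}\exp\Big(-\sum_{k=1}^p\B_k(zy+kz/p)\Big).\]
Under $y\mapsto y+1$, this is multiplied by $F(y)$. Like the expansion of $\gamma$, it lies in $1+z\,\CC_p[y][[z]]$. Their ratio is periodic in $y$, and hence independent of $y$. \qed

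\section*{Overconvergence}

Consider the matrix
\[ P=T^{-1}\,G\,S(p\eta z,Q^p).\]
Its coefficients are meromorphic on $\DD$, with poles at $1$ and the $\zeta$ only. Fix $\zeta$, and let $\|\cdot\|_\delta$ be the supremum norm on the small circle $|z|=\delta$ around it. Call a matrix $Y=\sum Y_\beta Q^\beta$ {\em tame} if $\|Y_\beta\|_\delta=O(\delta^{-|\beta|/p})$ for each sufficiently small $\delta$. Products of tame matrices are tame.

\medskip

{\tt Lemma 4.} {\em The matrices $P^{\pm1}$ are tame.}

\medskip

{\tt Proof.} By Lemma 3, we may assume that $\Delta$ converges near $z=0$, after moving a scalar into $U$. Write the Proposition as
\[ Y:=(\sigma_p\Delta)^{-1}\,T\,(\sigma_p\Delta)=S_\Omega U_2,\qquad U_2\equiv1\bmod Q.\]
On a fixed small circle, $\|Y_\beta\|\le C^{|\beta|}$ by Lemma 2. The coefficients of $S_\Omega$ and $U_2$ at $Q^\beta$ are the polar and the regular part of $Y_\beta$ minus products of earlier coefficients. Taking these parts does not increase the norm. By induction, $S_\Omega$ and $U_2^{\pm1}$ obey the same bound. For $U_2^{\pm1}$ it also holds inside the circle, so $U^{\pm1}$ are tame.

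By Lemma 1(c), $E=(\wt-1)\operatorname{Res}_{z=0}S'$. So the coefficients of $E$ grow at most exponentially. Write $S'=S(z,\tilde Q)V$ and $\hat V=z^{\wt}V$, with weights taken in $\tilde Q$. Lemma 1(b,c) gives
\[ \p_z\hat V=\hat V\cdot z^{\wt-2}E,\qquad \hat V|_{z=0}=1.\]
Take the Banach algebra of matrix series in $Q$ with bounded coefficients. Over it, $z^{\wt-2}E$ is a convergent power series in $z$. By the $p$-adic Cauchy theorem, so are $\hat V^{\pm1}$. A term of $V$ containing $Q^\beta$ has weight $|\beta|/p+O(1)$. Hence $V^{\pm1}$ are tame.

Next, let $\p$ act on $\tilde Q$, and write $\eta^{-\p-c_1/z}S(z,\tilde Q)=S(z,\tilde Q)V_1$. By (\ref{qde}), $z^{\wt}V_1$ is the value at $s=-\log\eta$ of the solution of $\p_sY=Y\cdot e^{s\p}E_0$ with $Y(0)=1$. Since $E_0$ is polynomial and $\eta(\zeta)=1$, the same argument shows that $V_1^{\pm1}$ are tame. By homogeneity,
\[ \eta^{-\p}S(z,\tilde Q)=(p\eta)^\mu\,S(p\eta z,Q^p)\,(p\eta)^{-\mu}.\]
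Together with Lemma 3, this yields $P=U^{-1}V^{-1}V_1\,(p\eta)^\mu$. \qed

\medskip

{\tt Proof of Theorem 1.} Multiply each term of $P$ and of $G$ which contains $Q^\beta$ and maps $\mu'$ to $\mu''$ by $(\varpi u)^{|\beta|+\mu''-p\mu'}$. All these exponents are integers. Call the results $\hat P$ and $\hat G$, and put $\hat T=(\varpi u)^{\wt}T$. Since $p\eta z=(\varpi u)^p\,b/\varpi$, we have
\[ \hat P=\hat T^{-1}\,\hat G\,S(b/\varpi,Q^p).\]

{\em The value at $q=1$.} By (\ref{lim}), $\hat T$ tends to $S(1/\varpi,Q)$. In $\hat G$, each root $x$ is replaced with $\varpi ux$, so that $py\to\varpi x-pa$. By (\ref{mor}), the factor of this root tends to
\[ -\Gamma_p(1+py)\prod_{k=1}^{\lfloor pa\rfloor}\frac{k+py}{\varpi}=-\frac{\Gamma_p(1-\{pa\}+\varpi x)}{(-\varpi)^{\lfloor pa\rfloor}}=\frac{\varpi^{-\lfloor pa\rfloor}}{\Gamma_p(\{pa\}-\varpi x)}.\]
The last step is the reflection formula. Also, $p\eta\,(\varpi u)^{1-p}\to1/p$. Thus $\hat P$ is regular at $q=1$, and its value there is $\Phi$.

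{\em The boundary of $\DD$.} Put $e=|\beta|$. On the boundary, $|\phi_1(w)|=|u|$, $|\phi_p(w)|=p^{-(p-1)/p}$, and $|\phi_{p^k}(w)|=1/p$ for $k\ge2$. The other $\phi_m(w)$ are units. By Lemma 2,
\[ \log_p|(\hat T^{\pm1})_\beta|\le e\Big(-\frac1{p-1}+\frac{p-1}{p^2}+\sum_{k\ge2}\frac1{p^k}\Big)+O(\log e)=-\frac e{p^2}+O(\log e).\]
By (\ref{den}) and $|b|=p^{1/p}$, the coefficients of $S(b/\varpi,Q^p)^{\pm1}$ obey the same bound. Hence on the boundary
\[ |\hat P_\beta|\le C\,(1+e)^C\,|b|^{-e/p},\qquad |b|>1 .\]

{\em The small circles.} Choose $\delta$ as in Lemma 4 for all $\zeta$. On these circles $|u|=|\varpi|$ and $|b|=\delta/|\varpi|^p$. Hence
\[ |\hat P_\beta|\le C\,|\varpi|^{e}\,|b|^{-e/p}.\]

Now let $k=\lfloor(1-\varepsilon)e/p\rfloor$ for a small $\varepsilon>0$. As $e\to\infty$, the function $b^k\hat P_\beta$ is exponentially small on the boundary of $\DD$, because $|b|>1$ there. It is also exponentially small on the small circles, provided that $|\varpi|\,|b|^{-\varepsilon/p}<1$ on them. It is analytic on the affinoid bounded by all these circles, and equals $\Phi_\beta$ at $q=1$. The maximum principle gives the required estimate. The same argument applies to $P^{-1}$. \qed

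\medskip

{\tt Corollary.} {\em Let $p^f\equiv1\bmod N$. Then $\Phi_0^{-f}$ preserves each sector and its filtration by degree. On the graded piece $H^j$, it acts by $p^{f\lfloor j/2\rfloor}\prod_x\mathfrak g(a)$, where $\mathfrak g(a)$ is a Gauss sum over $\mathbb F_{p^f}$.}

\medskip

{\tt Proof.} The root $x$ contributes $\prod_{i=0}^{f-1}\varpi^{\lfloor p\{p^ia\}\rfloor}\,\Gamma_p(\{p^ia\})$. By the Gross--Koblitz formula \cite{GK}, this equals $\mathfrak g(a)=-\sum_{t\ne0}[t]^{-a(p^f-1)}\chi(\operatorname{Tr}t)$. Here $[t]$ is the Teichm\"uller lift, and $\chi$ is the additive character attached to $\varpi$. \qed

\section*{Examples}

{\tt Example 1: $X=BG$.} Here $H$ is the center of the group algebra, $\1_g$ are the class sums, and $\Phi_0=\sigma_p$. So
\[ \Phi=\exp\Big(\varpi\sum_g\left(t_g^p\,\1_{g^p}-t_g\,\1_g\right)\Big)\,\sigma_p .\]
The theorem reduces to the overconvergence of Dwork's exponential, together with the congruence $\1_g^{\,p}\equiv\1_{g^p}\bmod p$.

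\medskip

{\tt Example 2: trivial stabilizers.} The constant term becomes
\[ \Phi_0=\prod_x\Gamma_p(\varpi x)\circ p^{-\nu}.\]
Up to normalization, this is the one conjectured in \cite{BPS}.

\medskip

{\tt Example 3: $X=\mathbb P(1,2)$.} The operator $\Phi_0^{-1}$ has eigenvalues $1$ and $p$ on the untwisted sector. On the twisted one, it acts by the quadratic Gauss sum $\varpi^{(p-1)/2}\Gamma_p(1/2)$.

\medskip

{\tt Remarks.} Bai, Pomerleano and Seidel \cite{BPS} stated the $p$-adic Gamma conjecture for monotone symplectic manifolds, and proved it for toric Fano manifolds and Grassmannians. A version for Calabi--Yau threefolds is studied in \cite{BLP}. Our subject has been the twisted sectors. On them, $\Phi_0$ is the $p$-adic counterpart of Iritani's orbifold Gamma class \cite{Ir}, and for hypergeometric equations constants of this shape go back to Dwork (see \cite{Ke}). Theorem 1 leaves out a finite set of primes depending on $X$, and does not determine the radius $R$.

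Exponential type was conjectured by Katzarkov, Kontsevich and Pantev \cite{KKP}. For monotone manifolds it was proved by Pomerleano--Seidel \cite{PS}, assuming a smooth anticanonical divisor, and by Chen \cite{Chen}. Theorem 2 establishes it for Fano orbifolds at algebraic values of the parameters.

The decomposition of inertia strata into stems, legs and tails is due to Givental and Tonita \cite{GiTo}. Its version with unordered markings is due to Givental \cite{Gi}, and an orbifold version with ordered markings to Tonita and Tseng \cite{TT}. We have proved the combination needed here. Quantum K-theory at roots of unity has been related to Frobenius twists and Frobenius structures, for quiver varieties and $q$-hypergeometric equations, in \cite{KS, Sm}. The function $\gamma$ is a variant of Koblitz's $q$-analogue of $\Gamma_p$ \cite{Ko}.

\end{document}
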